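\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.3in]{geometry}

\def\ge{\geqslant}\def\le{\leqslant}
\def\ZZ{\mathbb Z}\def\QQ{\mathbb Q}\def\RR{\mathbb R}\def\FF{\mathbb F}
\def\AA{\mathbb A}\def\GG{\mathbb G}
\def\GL{\mathrm{GL}}\def\co{\mathcal O}
\def\cA{\mathcal A}\def\cD{\mathcal D}\def\cG{\mathcal G}\def\cJ{\mathcal J}
\def\cL{\mathcal L}\def\cW{\mathcal W}\def\cX{\mathcal X}\def\sK{\mathscr K}
\def\fM{\mathfrak M}\def\fS{\mathfrak S}\def\fg{\mathfrak g}\def\fn{\mathfrak n}
\def\Fb{\bar{\mathbb F}_p}\def\eps{\varepsilon}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\slk}{sl}
\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\pr}{pr}\DeclareMathOperator{\wt}{wt}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
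\newtheorem{question}[thm]{Question}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}

\begin{document}

\title[Components of crystalline deformation rings]{Components of crystalline deformation rings of minimal regular weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\bar\rho$ be a semisimple $n$-dimensional mod $p$ Galois representation of an arbitrary $p$-adic field, with $p>2n^4$. We show that the irreducible components of its crystalline deformation ring with Hodge--Tate weights $0,1,\dots,n-1$, if this ring is non-zero, are in bijection with the connected components of a Kisin variety. No genericity, bound on ramification or base change is needed. We list the components when the ramification index is at least $p+n+2$. In that range the ring is a domain for absolutely irreducible $\bar\rho$, which is the analogue of Kisin's connectedness conjecture in regular weight. This analogue can fail for smaller ramification index.
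\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a $p$-adic field with ramification index $e$ and residue field $k$ of degree $f$ over $\FF_p$. Let $\bar\rho:\Gamma_K\to\GL_n(\FF)$ be a representation of its absolute Galois group over a finite field, with $n\ge2$. The Taylor--Wiles--Kisin method propagates automorphy along the irreducible components of the crystalline deformation rings of $\bar\rho$, so one wants to know these components. For Hodge--Tate weights in $\{0,1\}$, Kisin \cite{K09} identified them with the connected components of a projective variety of lattices, now called a \emph{Kisin variety}. He conjectured that this variety is connected when $\bar\rho$ is absolutely irreducible. The case $n=2$ was settled by Kisin, Gee, Imai and Hellmann \cite{K09,G,I,H}. Chen and Nie \cite{CN} proved further cases, and found counterexamples for $n=3$ and $n=4$.

When $n\ge3$, weights in $\{0,1\}$ are not regular. The weight attached to automorphic forms with trivial coefficients is instead
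\[\eta=(n-1,\dots,1,0)\]
at every embedding of $K$. Let $\co$ be the ring of integers of a $p$-adic field containing the Galois closure of $K$, with uniformizer $\varpi$ and residue field $\FF$. Let $R(\bar\rho)$ be the reduced $\co$-flat quotient of the framed deformation ring which classifies crystalline lifts of weight $\eta$ \cite{K08}. Our convention is that the cyclotomic character has weight $-1$; its reduction is denoted by $\omega$.

\begin{question}
What are the irreducible components of $\Spec R(\bar\rho)$? Is there at most one when $\bar\rho$ is absolutely irreducible?
\end{question}

If $e=1$ and $p>n$, then $R(\bar\rho)$ is formally smooth by Fontaine--Laffaille theory \cite[Lemma 2.4.1]{CHT}. Other weights and types over unramified fields are treated in \cite{B20,LLLM}, and local models under an upper bound on $e$ are studied in \cite{B23,PY}. For $n\ge3$ and unbounded $e$, the closest work is that of Bartlett, Le Hung and Levin \cite{BLL}. For $n=3$, $p\ge5$ and $3\mid e$ they construct a normal partial resolution, and they deduce that three-dimensional potentially crystalline representations of weight $\eta$ are potentially diagonalizable. Their proof depends on $(2,1,0)$ being quasi-minuscule. The difficulty for $n\ge3$ is that Breuil--Kisin modules of crystalline representations satisfy a differential equation, the monodromy condition. Because of it, Kisin's resolution is not known to be normal.

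In this paper we answer the question for semisimple $\bar\rho$ of any dimension, over any $K$, under the standing hypothesis
\[p>2n^4.\]

To state the answer we recall the Kisin variety. Let $K_\infty$ be obtained from $K$ by adjoining compatible $p$-power roots of a uniformizer. Put $L=\Fb((u))$ and $\co_L=\Fb[[u]]$. The \'etale $\varphi$-module attached covariantly to $\bar\rho|_{\Gamma_{K_\infty}}$ becomes, after extension of scalars, a sum $M=\bigoplus_{j\in\ZZ/f}M_j$ of $n$-dimensional $L$-vector spaces. It carries maps $\varphi:M_{j-1}\to M_j$ which are $\Fb$-linear and semilinear for $u\mapsto u^p$. The Kisin variety $C_{e\eta}(\bar\rho)$ is the reduced projective $\FF$-scheme whose $\Fb$-points are the lattices $\fM=\bigoplus\fM_j\subset M$ on which every $\varphi:\fM_{j-1}\to\fM_j$ has elementary divisors $\le e\eta$. The monodromy condition does not appear in this definition.

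\begin{thm*}[\ref{thmA}]
Let $\bar\rho$ be semisimple, and suppose that $R(\bar\rho)\ne0$ or that $e>n^3$. Then reduction of Breuil--Kisin modules induces a bijection
\[\pi_0\big(\Spec R(\bar\rho)[\tfrac1p]\big)\xrightarrow{\ \sim\ }\pi_0\big(C_{e\eta}(\bar\rho)\big).\]
\end{thm*}

Since $R(\bar\rho)[1/p]$ is regular, the left side is the set of irreducible components of $\Spec R(\bar\rho)$. For $e>n^3$ the theorem also decides whether $\bar\rho$ has a crystalline lift of weight $\eta$.

An \emph{admissible decomposition} of $\bar\rho$ is a sequence $(V_1,\dots,V_s)$ of isomorphism classes of non-zero representations over $\Fb$, with sum $\bar\rho\otimes\Fb$, which has the following property. For each $t\le s$, the determinant of $V_1\oplus\dots\oplus V_t$ equals $\omega^{-i(i-1)/2}$ on inertia, where $i$ is the dimension of this partial sum.

\begin{thm*}[\ref{thmB}]
If $\bar\rho$ is semisimple and $e\ge p+n+2$, then the geometric connected components of $C_{e\eta}(\bar\rho)$ are in bijection with the admissible decompositions of $\bar\rho$.
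\end{thm*}

\begin{cor*}[\ref{corA}]
Suppose $e\ge p+n+2$.
\begin{enumerate}
\item If $\bar\rho$ is absolutely irreducible, then $R(\bar\rho)$ is a domain when $\det\bar\rho=\omega^{-n(n-1)/2}$ on inertia, and is zero otherwise.
\item If $\bar\rho$ is trivial and $p-1$ divides $e$, then $\Spec R(\bar\rho)$ has exactly $2^{n-1}$ irreducible components.
\end{enumerate}
\end{cor*}

Some condition on $e$ is needed: in \S\ref{example} we give an absolutely irreducible $\bar\rho$, with $n=3$ and $e$ close to $2p/3$, for which there are two components. As a further application, potentially crystalline representations of weight $\eta$ are potentially diagonalizable in every dimension $n$ with $p>2n^4$, over an explicit extension (Corollary \ref{corB}). We have not tried to optimize the bound on $p$, and we do not determine the components for non-semisimple $\bar\rho$.

The proof does not establish normality of any resolution. We use the moduli space $Y$ of mod $p$ Breuil--Kisin modules with a truncated connection. Up to a choice of bases, this is the space $Y^\nabla_{\le\lambda}$ of \cite{BLL}, whose dimension is estimated there for $n=3$. Our main step is to show, for all $n$ and $e$, that $Y$ has the expected dimension and is smooth in codimension one. The obstructions come from the monomials $u^{pi-1}$, which have no primitive in characteristic $p$. Their number grows with $e$, but we bound the ones that matter at a given point by a small multiple of the expected codimension of its stratum. Grothendieck's connectedness theorem then shows that the branches of $Y$ come from those of a space $Z$ in which Frobenius has been forgotten, and on which loop rotation acts. We show that the main component of $Z$ is unibranch at torus fixed points, by a contraction argument of the kind introduced in \cite{LLLM}. Finally, the curves with which Chen and Nie contract a semi-module stratum become group orbits in $Z$. They therefore lie on every branch, and lift to the normalization of Kisin's resolution.

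The article is organized as follows. Section \ref{sec2} studies $Y$ and $Z$. Section \ref{sec3} constructs the contracting curves in the Kisin variety. Section \ref{sec4} compares $Y$ with crystalline deformation spaces. The main theorems and the counterexample are in Section \ref{sec5}, and the applications are in Section \ref{sec6}.

\section{Lattices with a connection}\label{sec2}

In Sections \ref{sec2}--\ref{sec4} we assume $e\ge2$. We write $x_+=\max(x,0)$ and
\[h=n-1,\quad d_i=\frac{i(i-1)}2,\quad d=d_n,\quad N=2eh,\quad \eps=\frac e{p-1},\quad r=\lfloor\eps h\rfloor .\]
Note that $r<e/(2n^3)$. The $u$-adic valuation is denoted by $v$, and the derivative of a matrix $X$ with respect to $u$ by $X'$.

\subsection{The permutohedron}
Let $P\subset\RR^n$ be the convex hull of the permutations of $\eta$. For $\nu\in\RR^n$ and $J\subset\{1,\dots,n\}$ put $\nu(J)=\sum_{a\in J}\nu_a$, and define the slack
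\[\slk_\nu(J)=e(\eta_1+\dots+\eta_{|J|})-\nu(J).\]
Then $eP$ consists of the vectors with sum $ed$ all of whose slacks are non-negative. For such a vector, $\nu(J)-ed_{|J|}$ is the slack of the complement of $J$. We call $J$ \emph{tight} if its slack is zero.

\begin{lem}\label{polytope}
Let $\nu\in eP$.
\begin{enumerate}
\item If $a\in J$ and $b\notin J$, then $2\slk_\nu(J)\ge e-\nu_a+\nu_b$. In particular $\nu_a-\nu_b\ge e$ if $J$ is tight, so the tight sets form a chain.
\item Suppose $\nu$ is integral and dominant, and put $\delta(\nu)=\sum_{a<b}(e-\nu_a+\nu_b)_+$. Then $\nu_a-\nu_{a+1}\le e+\delta(\nu)$, and $\nu_a-\nu_b\ge e(b-a)-\delta(\nu)$ for $a<b$. Moreover $\delta(\nu)\ge2$ unless $\nu=e\eta$.
\item If $\nu$ is integral and $e\ge n^3$, then $\nu$ is a sum of $e$ permutations of $\eta$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The slacks of $J\setminus\{a\}$ and $J\cup\{b\}$ add up to $2\slk_\nu(J)-e+\nu_a-\nu_b$.

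(2) Put $g_i=\nu_i-\nu_{i+1}$ and $c_i=\slk_\nu(\{1,\dots,i\})$, so that $e-g_i=2c_i-c_{i-1}-c_{i+1}$. We have $\sum(e-g_i)_+\le\delta(\nu)$ and $\sum(e-g_i)\ge0$, which give the two inequalities. If $\nu\ne e\eta$, then the sum of the $e-g_i$ over a maximal interval on which $c_i$ attains its maximum is at least $2$.

(3) We may assume that $\nu$ is dominant. The dominant part of $eP$ is defined by $c_i\ge0$ and $g_i\ge0$ for $1\le i<n$. By (1), $c_i$ and $g_i$ cannot both vanish, so at a vertex exactly one of them vanishes for each $i$. Each vertex is therefore obtained by averaging $e\eta$ over consecutive blocks, and has the form $\frac e2(\eta+w\eta)$; compare \cite{CKM}. By Carath\'eodory's theorem,
\[\nu=\frac e2\eta+\sum_{i=1}^nt_iw_i\eta,\qquad t_i\ge0,\quad\sum t_i=\frac e2 .\]
Subtract $\sum\lfloor t_i\rfloor w_i\eta$, and put $e_1=e-\sum\lfloor t_i\rfloor\ge e/2$. The remainder is $e_1\eta-\sum b_i\alpha_i$, where the $\alpha_i$ are the simple coroots and the $b_i$ are integers with $0\le b_i\le n^3/4$. Take $e_1$ copies of $\eta$. Subtract $\alpha_i$ from the first $b_i$ copies if $i$ is odd, and from the last $b_i$ copies if $i$ is even. Since $b_i+b_{i+1}\le e_1$, no copy loses two adjacent coroots. So each copy remains a permutation of $\eta$.
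\end{proof}

\subsection{The schemes $Z$ and $Y$}
Let $\fg=M_n(\co_L)$, and let $\fn\subset\fg$ be the strictly upper triangular matrices. Call a matrix $X$ of power series \emph{bounded} if its $i\times i$ minors are divisible by $u^{ed_i}$ for all $i$, and $\det X$ is $u^{ed}$ times a unit. Then $u^{eh}X^{-1}$ is integral. Over a field, $X$ is bounded if and only if its elementary divisors are $\le e\eta$, if and only if $u^{eh}X^{-1}$ is bounded.

Let $\cG$ be the $\Fb$-scheme of bounded matrices modulo right multiplication by matrices congruent to $1$ modulo $u^N$. It is a $\GL_n(\co_L/u^N)$-torsor over a closed subscheme of the affine Grassmannian. It is stratified by the double cosets $\cG_\nu$ of the $u^\nu$, for dominant integral $\nu\in eP$. The open subscheme with underlying set $\cG_{e\eta}$ is smooth, because row and column operations bring any of its points over an Artinian ring to $u^{e\eta}$.

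Let $Z\subset\cG\times\fg/u^N$ be the closed subscheme of pairs $(X,C)$ for which
\[B=B(X,C):=u^eX^{-1}(X'+CX)\]
is integral. This says that $u^e(\frac d{du}+C)$ preserves the lattice spanned by the columns of $X$. The class of $B$ modulo $u^e$ is well defined on $Z$. Put $G=\GL_n(\co_L/u^{2N})$. The connected algebraic group $H=(G\times G)\rtimes\GG_m$ acts on $Z$ by
\[(g_1,g_2)\cdot(X,C)=(g_1Xg_2^{-1},\ g_1Cg_1^{-1}-g_1'g_1^{-1}),\qquad s\cdot(X,C)=(X(su),\ sC(su)).\]
The fibre of $Z$ over $u^\nu$ is the linear space defined by $v(C_{ab})\ge\nu_a-\nu_b-e$. Hence the preimage $Z_\nu$ of $\cG_\nu$ is smooth and irreducible, with
\begin{equation}\label{dimZ}
\dim Z_\nu=2n^2N+\sum_{a<b}\min(e,\nu_a-\nu_b)=2n^2N+ed-\delta(\nu).
\end{equation}
Let $Z^+$ be the closure of the open subscheme $Z_{e\eta}$. It is the only irreducible component of $Z$ of maximal dimension.

Fix $\kappa=(\kappa_j)\in\co_L^{\ZZ/f}$, and let $\varphi$ act on $\co_L$ by $u\mapsto u^p$. Let $Y\subset Z^f$ be the closed subscheme of those $(X_j,C_j)_j$ which satisfy
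\begin{equation}\label{defY}
C_{j+1}\equiv\kappa_ju^{p-1}\varphi\big(B(X_j,C_j)\big)\pmod{u^N}\qquad(j\in\ZZ/f).
\end{equation}
These are $fn^2N$ equations, so the expected dimension of $Y$ is
\[D=f(n^2N+ed).\]
Put $Y^+=Y\cap(Z^+)^f$. The group $H^f$ does not preserve $Y$.

\subsection{The dimension estimate}

\begin{prop}\label{dimension}
There is an open subscheme $Y^\circ\subset Y\cap Z_{e\eta}^f$, smooth of pure dimension $D$, such that $\dim(Y\setminus Y^\circ)\le D-2$.
\end{prop}

\begin{proof}
Fix dominant integral $\nu_j\in eP$ for $j\in\ZZ/f$. We work on $\Omega=(G\times G\times\fg/u^N)^f$, whose points $(g_j,\tilde g_j,C_j)_j$ we represent by polynomials of least degree. The formula $X_j=g_ju^{\nu_j}\tilde g_j$ defines a smooth surjection $\Omega\to\prod_j(\cG_{\nu_j}\times\fg/u^N)$, of relative dimension $D_0$ say. We often omit the index $j$. Put
\[\hat C=g^{-1}Cg+g^{-1}g',\qquad\hat B=u^eu^{-\nu}\hat Cu^\nu+u^{e-1}\mathrm{diag}(\nu),\]
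so that $B\equiv\tilde g^{-1}\hat B\tilde g$ modulo $u^e\fg$. The preimage of $Y$ in $\Omega$ is defined by the equations
\begin{itemize}
\item[(i)] $v(\hat C_{ab})\ge(\nu_a-\nu_b-e)_+$ for $a<b$, at every $j$;
\item[(ii)] $C_{j+1}\equiv\kappa_ju^{p-1}\varphi(\tilde g_j^{-1}[\hat B_j]\tilde g_j)$ modulo $u^N$, where $[\,\cdot\,]$ discards the polar part.
\end{itemize}
Let $\pr:\fg\to\fn/u^{eh}$ be the projection onto the strictly upper triangular part. Since $\nu$ is dominant, $\hat B$ modulo $u^e$ depends only on $\pr\hat C$.

Consider a point of this preimage. At each $j$ define
\[t=\min\Big(e,\ \max_a\big(v(\hat C_{a,a+1})-(\nu_a-\nu_{a+1}-e)_+\big)\Big),\qquad m=\delta(\nu)+t.\]
Let $\ell$ be the dimension of the cokernel of $\pr\circ\nabla$, where $\nabla:\fg\to\fg$ is given by $\nabla x=x'+[\hat C,x]$.

\emph{Claim:} $\ell\le d\lfloor2nh(m+1)/p\rfloor$.

We first deduce the proposition. As $p>2n^4$, the Claim gives $\ell=0$ for $m\le3$, and $\ell<(m+1)/2$ in general. Hence $m-\ell\ge\min(m,2)$.

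At each $j$, strengthen (i) by requiring $t_j$ more coefficients to vanish in a superdiagonal entry at which the maximum defining $t_j$ is attained. Our point satisfies the strengthened equations. Consider tangent vectors which fix the $\tilde g_j$, move $g_j$ in the direction $g_jx_j$, and move $C_j$ in the direction $\dot C_j$. They move $\hat C_j$ in the direction $\nabla x_j+g_j^{-1}\dot C_jg_j$. So on these vectors the differential of the map $(\pr\hat C_j,C_j)_j$ has corank $\sum\ell_j$. For fixed $\tilde g_j$, the equations are functions of $(\pr\hat C_j,C_j)_j$ with independent differentials. Indeed, those in (i) are coordinates of $\pr\hat C_j$, and those in (ii) express $C_{j+1}$ in terms of $\pr\hat C_j$. The Jacobian matrix of the equations therefore has corank at most $\sum\ell_j$. By the count in \eqref{dimZ}, the scheme they define has dimension at most
\begin{equation}\label{bound}
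D_0+D-\sum_j(m_j-\ell_j)\le D_0+D-\sum_j\min(m_j,2)
\end{equation}
at our point. There are finitely many such schemes, so the points with some $m_j\ge2$ form a set of dimension at most $D_0+D-2$. If all $m_j\le1$, then all $\nu_j=e\eta$ by Lemma \ref{polytope}(2), and all $\ell_j=0$. In that case the original equations (i) and (ii) have independent differentials, and $Y$ is smooth of dimension $D$ at the image of the point. This proves the proposition.

It remains to prove the Claim. The coefficient of $u^i$ in $\nabla x$ is $i+1$ times the coefficient of $u^{i+1}$ in $x$, plus a linear function of the lower coefficients of $x$. Hence, for every $i_0$,
\begin{equation}\label{cartier}
\text{the map }\fg\to\fn/u^{i_0}\text{ induced by }\nabla\text{ has corank at most }d\lfloor i_0/p\rfloor.
\end{equation}
If $e<2n(m+1)$, we take $i_0=eh$ and are done.

Suppose $e\ge2n(m+1)$. Then $t<e$. By Lemma \ref{polytope}(2), the entries $F_a=\hat C_{a,a+1}$ have valuation at most $m$, and $v(\hat C_{ab})\ge e(b-a-1)-m$ for $b\ge a+2$. Put $\gamma=hm+2$ and
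\[\wt(x)=\min_{a,b}\big(v(x_{ab})-\gamma(b-a)\big),\]
so that $\wt(xy)\ge\wt(x)+\wt(y)$. Let $F$ be the superdiagonal part of $\hat C$. Since $e\ge m+2\gamma$, we have $\wt(\hat C-F)\ge0$.

Let $y\in\fn$ with $\wt(y)\ge0$. Define an upper triangular matrix $x$ with zero first row by
\[x_{a+1,b}=F_a^{-1}(y_{ab}+x_{a,b-1}F_{b-1})\qquad(a<b).\]
Then $[F,x]=y$. The recursion involves at most $h$ successive divisions, so $\wt(x)\ge\wt(y)+\gamma-hm=\wt(y)+2$. In particular $x\in\fg$, and $\nabla x-y=x'+[\hat C-F,x]$ has weight at least $\wt(y)+1$. By successive approximation, $y$ is the strictly upper triangular part of an element of $\nabla\fg$. This applies to all $y\in u^{\gamma h}\fn$. The Claim now follows from \eqref{cartier} with $i_0=\gamma h\le2nh(m+1)$.
\end{proof}

\subsection{Branches}

\begin{prop}\label{unibranch}
If $\nu\in\ZZ^n$ and $z=(u^\nu,0)$ lies in $Z^+$, then $\Spec\widehat\co_{Z^+,z}$ is irreducible.
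\end{prop}

\begin{proof}
Let $Z(0)$ and $Z^+(0)$ be the loci where $C=0$. Then $Z(0)$ is the scheme $Y$ for $f=1$ and $\kappa=0$. In this proof we write $D=n^2N+ed$.

We first show that $Z(0)$ has at most one irreducible component of dimension $D$. By \eqref{bound}, outside a subset of smaller dimension we have $X=gu^{e\eta}\tilde g$ with $m=0$. Since $e\ge2$, the matrix $\hat B$ is then regular nilpotent modulo $u$. So the lattice $X\co_L^n$ is generated by a single vector $\xi$ under $u^e\frac d{du}$. It therefore has the basis
\[\xi,\ u^e\xi',\ \dots,\ u^{eh}\xi^{(h)}.\]
Comparing determinants shows that the Wronskian of $\xi$ is a unit. Conversely, for any $\xi\in\co_L^n$ with unit Wronskian, these vectors span a lattice of type $e\eta$ stable under $u^e\frac d{du}$. The jets of such $\xi$ form an open subset of an affine space. So these lattices, with all their bases, form an irreducible subset of $Z(0)$, and the assertion follows.

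Every component of $Z^+(0)$ has dimension at least $\dim Z^+-n^2N=D$. Hence $Z^+(0)$ is irreducible of dimension $D$, and its generic point lies in $Z_{e\eta}$. Its image in the affine Grassmannian is stable under the action $X\mapsto s^{-\nu}X(su)$ of $\GG_m$. As $s\to\infty$, this action contracts the open cell $u^\nu\ker(\GL_n(\Fb[u^{-1}])\to\GL_n(\Fb))$ to $u^\nu$. Near $u^\nu$ the reduced image is thus the spectrum of a positively graded domain, whose completion at the vertex is again a domain. Therefore $\Spec\widehat\co_{Z^+(0),z}$ is irreducible.

Each irreducible component of $\Spec\widehat\co_{Z^+,z}$ meets the locus $C=0$ in dimension at least $D$, and so contains the generic point of this locus. That point lies over the smooth scheme $Z_{e\eta}$. It is therefore regular, and lies on only one component.
\end{proof}

A \emph{branch} of $Y$ at a closed point $y$ is an irreducible component of dimension $D$ of $\Spec\widehat\co_{Y,y}$. We use Grothendieck's connectedness theorem \cite[XIII, 2.1]{SGA2} in the following form. Divide a complete noetherian local domain of dimension $D+i$ by $i$ non-units. Then the spectrum of the quotient cannot be disconnected by removing a closed subset of dimension at most $D-2$.

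\begin{prop}\label{branches}
Let $y\in Y(\Fb)$.
\begin{enumerate}
\item There is a branch at $y$ if and only if $y\in Y^+$. In that case the union of the branches is $\Spec\widehat\co_{Y^+,y}$, and $\Spec\widehat\co_{Y,y}$ is reduced at their generic points.
\item If each coordinate of $y$ lies in the $H$-orbit of some $(u^\nu,0)$, then there is at most one branch at $y$.
\item Let $a:\GG_m\to H^f$ be a homomorphism with $a(s)y\in Y$ for all $s$. Then every branch at $y$ contains the germ of the curve $s\mapsto a(s)y$ at $s=1$.
\end{enumerate}
\end{prop}

\begin{proof}
Every component of $Y^+$ has dimension at least $D$ by Krull's theorem, and $Y^\circ\subset Y^+$. So (1) follows from Proposition \ref{dimension}.

Let $\tilde Z\to(Z^+)^f$ be the normalization, let $\tilde Y$ be the preimage of $Y$, and let $\tilde y\in\tilde Y$ lie over $y$. The ring $\widehat\co_{\tilde Y,\tilde y}$ is the quotient of the domain $\widehat\co_{\tilde Z,\tilde y}$, of dimension $D+fn^2N$, by $fn^2N$ elements. The map $\tilde Y\to Y$ is finite, and is an isomorphism over $Y^\circ$. So the preimage of $Y^\circ$ in $\Spec\widehat\co_{\tilde Y,\tilde y}$ is regular, and its complement has dimension at most $D-2$. This preimage is dense by Krull's theorem and connected by Grothendieck's theorem. Hence $\Spec\widehat\co_{\tilde Y,\tilde y}$ is irreducible. The branches at $y$ are thus the images of these spectra, as $\tilde y$ runs over the points above $y$.

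In case (2) there is at most one $\tilde y$, by Proposition \ref{unibranch}. In case (3) the action of $H^f$ lifts to $\tilde Z$, and for every $\tilde y$ the curve $s\mapsto a(s)\tilde y$ lies in $\tilde Y$.
\end{proof}

\subsection{Points of the main component}
The next proof separates the zeros of $u^e$, as in the degenerations of products of flag varieties in \cite{B23}.

\begin{prop}\label{main component}
Suppose $e>n^3$. Let $\nu\in eP$ be integral, and let $g\in\GL_n(L)$ with $u^rg$ and $u^rg^{-1}$ integral. If $X=u^\nu g$ is bounded, then $(X,0)\in Z^+$.
\end{prop}

\begin{proof}
Put $l=4r+1$. If $r\ge1$, then $e>2n^3r$ and $l\le5r$. So in all cases
\begin{equation}\label{room}
e-l\ge n^3,\qquad e\ge nr+ln^2/2.
\end{equation}
We may multiply $X$ on the left by a permutation matrix and on the right by an element of $\GL_n(\co_L)$. So we may assume that $\nu$ is dominant and that $g=u^\zeta g_0$, where $g_0$ is upper unipotent with entries in $\Fb[u^{\pm1}]$. Then $|\zeta_a|\le r$, $\sum\zeta_a=0$, and $u^{2r}g_0^{\pm1}$ is integral. The principal minors of $X$ show that $\nu+\zeta\in eP$.

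We claim that $\nu+\zeta-l\eta\in(e-l)P$. We need
\[\slk_{\nu+\zeta}(J)\ge l\big(\eta_1+\dots+\eta_{|J|}-\eta(J)\big)\quad\text{for all }J.\]
If $J$ is an initial segment, the right side is zero. Otherwise there are $a\in J$ and $b\notin J$ with $b<a$. By Lemma \ref{polytope}(1) the left side is then at least $e/2-nr/2$, while the right side is at most $ln^2/4$. So the claim follows from \eqref{room}. By Lemma \ref{polytope}(3), applied with $e-l$ in place of $e$, we can write $\nu+\zeta-l\eta=\sum_{i=1}^{e-l}w_i\eta$.

Choose distinct $z_1,\dots,z_{e-l}\in\Fb^\times$, and put $E_\tau=u^l\prod(u-\tau z_i)$ for $\tau\in\AA^1$. Let $\cW$ be the variety of triples $(\tau,\Lambda,C)$ of the following kind. Here $\Lambda\subset\Fb[u]^n$ is a submodule of colength $ed$ with $\bigwedge^i\Lambda$ divisible by $E_\tau^{d_i}$ for all $i$. The matrix $C$ is polynomial of degree less than $N$, and $E_\tau(\frac d{du}+C)$ preserves $\Lambda$. The fibre of $\cW$ at $\tau=0$ is $Z$ with the basis of the lattice forgotten.

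Let $\cW^\circ$ be the locus where $\tau\ne0$ and $\Lambda$ has type $l\eta$ at $0$ and type $\eta$ at each $\tau z_i$. Such pairs $(\tau,\Lambda)$ form a smooth irreducible variety of dimension $1+e\sum_{a<b}(b-a)$. For each pair, $C$ is subject to $e\sum_{a<b}(b-a-1)$ affine-linear conditions on its jets at the zeros of $E_\tau$. These are independent by the Chinese remainder theorem, since $eh\le N$. So $\cW^\circ$ is irreducible of dimension $1+n^2N+ed$, and the fibre of its closure at $\tau=0$ has pure dimension $n^2N+ed$. By \eqref{dimZ}, this fibre lies in the image of $Z^+$.

Now consider
\[X_\tau=\prod_i(u-\tau z_i)^{w_i\eta}\cdot u^{l\eta}g_0,\qquad X_0=X.\]
Since $l\ge2r$, we have $u^{l\eta}g_0u^{-l\eta}\in\GL_n(\Fb[u])$. Let $\tau\ne0$. At $\tau z_i$, the lattice spanned by $X_\tau$ is the diagonal lattice of type $w_i\eta$. At $0$ it has type $l\eta$, and $X_\tau^{-1}X_\tau'$ has a pole of order at most $4r+1=l$. Thus $(\tau,X_\tau\Fb[u]^n,0)\in\cW^\circ$, and we let $\tau$ tend to $0$.
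\end{proof}

\section{Kisin varieties of semisimple $\varphi$-modules}\label{sec3}

From now on $\bar\rho$ is semisimple, and $\sK=C_{e\eta}(\bar\rho)\otimes\Fb$. Given bases $\mathbf e_j$ of the $\fM_j$, we define matrices $A_j$ and $X_j$ by
\[\varphi(\mathbf e_{j-1})=\mathbf e_jA_j,\qquad X_j=u^{eh}A_j^{-1}.\]
So $\fM\in\sK$ if and only if all $X_j$ are bounded. A change of bases replaces $X_j$ by $\varphi(g_{j-1})^{-1}X_jg_j$.

\subsection{The grading}
The representation $\bar\rho$ is trivial on wild inertia, and $\Gamma_K$ is generated by wild inertia and $\Gamma_{K_\infty}$. Each irreducible summand of $\bar\rho\otimes\Fb$ is induced from a character of an unramified extension. Consequently $M$ has a basis $(m_a)_{a\in I}$, with $I=\coprod_jI_j$ and $m_a\in M_j$ for $a\in I_j$, such that
\[\varphi(m_a)\in\Fb^\times u^\ZZ m_{wa}\]
for a permutation $w$ of $I$. The orbits of $w$ correspond to the irreducible summands. We give isomorphic summands identical presentations.

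There are unique degrees $\deg m_a\in\ZZ_{(p)}$ such that, with $\deg u=1$, the map $\varphi$ multiplies degrees by $p$. Their classes modulo $\ZZ$ encode the characters of tame inertia in $\bar\rho$. In particular they are distinct on the intersection of $I_j$ with an orbit of $w$. A character equals $\omega^{-i}$ on inertia exactly when the degrees of its $\varphi$-module are congruent to $i\eps$ modulo $\ZZ$.

For $m\in M_j$ let $v(m)$ be the least degree of a homogeneous component of $m$. A lattice is \emph{graded} if it has a homogeneous basis, and \emph{monomial} if it has a basis of the form $(u^{i_a}m_a)$. The lowest-degree components of the elements of a lattice $\fM$ span a graded lattice $\gr\fM$.

\begin{lem}\label{sandwich}
If $\fM\in\sK$, then $\{v>\eps h-1\}\subset\fM_j\subset\{v\ge0\}$. In particular $\sK$ has at most one point if $eh<p-1$.
\end{lem}

\begin{proof}
The lattice $\fM$ is $\varphi$-stable and $v$ is bounded below on it, so $v\ge0$ on $\fM$. The dual lattice is stable under $u^{eh}\varphi$, so in the same way $v\ge-\eps h$ on it. A vector with $v>\eps h-1$ therefore pairs integrally with the dual lattice. (This proof also applies when $e=1$.)
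\end{proof}

Let $q$ be a common denominator of the degrees, prime to $p$. Let $s\in\GG_m$ act on elements of degree $x$ by $s^{qx}$. This action is semilinear for $u\mapsto s^qu$, and its fixed lattices are the graded ones. So the graded points of $\sK$ form a closed subvariety $\sK^{\gr}$.

\begin{lem}\label{monomial}
Every irreducible component of $\sK^{\gr}$ contains a monomial lattice.
\end{lem}

\begin{proof}
The torus which scales the irreducible summands of $M$ acts on each component, and has a fixed point there. A fixed point is a sum of graded lattices in the irreducible summands. These are monomial, because the degrees in such a summand are distinct modulo $\ZZ$ at each $j$.
\end{proof}

\subsection{Contracting curves}
The action of $\GG_m$ does not commute with $\varphi$. Following Chen and Nie \cite[Lemma 2.1, Proposition 2.2]{CN}, we transport it through the Lang map.

\begin{prop}\label{contraction}
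Let $\fM\in\sK(\Fb)$. There is a family $(\fM_s)_{s\in\AA^1}$ in $\sK$, equipped with bases, such that $\fM_1=\fM$, $\fM_0=\gr\fM$, and the points $y_s=(X_{s,j},0)_j$ have the following properties.
\begin{enumerate}
\item $y_s\in Y$ for any choice of $\kappa$, and $y_s\in Y^+$ if $e>n^3$.
\item $y_s=a(s)y_1$ for $s\ne0$, where $a:\GG_m\to H^f$ is a homomorphism.
\item Each coordinate of $y_0$ lies in the $H$-orbit of some $(u^\nu,0)$.
\end{enumerate}
Properties (1) and (3) do not depend on the bases.
\end{prop}

\begin{proof}
Let $\cJ\subset\prod_j\GL(M_j)$ be the pro-unipotent group of those $g$ for which $g-1$ strictly increases $v$. Choose homogeneous bases $\mathbf e^0_j$ of $\gr\fM_j$, with vectors of degrees $x_j$, and lift them to $\fM_j$. This gives $g\in\cJ$ with $\fM=g\gr\fM$.

Define $\iota:\cJ\to\cJ$ by $\iota(g)\varphi=\varphi g$. If $g-1$ increases $v$ by at least $t$, then $\iota(g)-1$ increases it by at least $pt$. So $g\mapsto z=\iota(g)^{-1}g$ is an automorphism of the scheme $\cJ$, with inverse $z\mapsto\cdots\iota^2(z)\iota(z)z$. The conjugates $z_s=szs^{-1}$ extend to a morphism $\AA^1\to\cJ$ with $z_0=1$. Let $g_s$ correspond to $z_s$, and let $\fM_s$ be the lattice with basis $g_s\mathbf e^0$. Its matrices are given by
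\[u^{eh}z_s\mathbf e^0_j=\varphi(\mathbf e^0_{j-1})X_{s,j}.\]
Applying $s$ to this identity for $z_1$, we obtain
\[X_{s,j}=s^{pqx_{j-1}}\,X_{1,j}(s^qu)\,s^{-q(x_j+eh)}\qquad(s\ne0).\]
Hence $\fM_s\in\sK$ for $s\ne0$, and so for all $s$. Once (1) is known, this formula gives (2).

Write $X_{0,j}=g_1u^\nu g_2$, where $g_1,g_2\in\GL_n(\co_L)$ are homogeneous changes of bases and $\nu\in eP$. All homogeneous bases of the lattice spanned by $\varphi(\mathbf e^0_{j-1})$ have the same degrees, and these lie in $p\ZZ_{(p)}$. So the entries of $g_1$ are monomials in $u^p$, and $g_1'=0$. This gives (3).

We have $X_{s,j}=g_1u^\nu g_3$, where $g_3$ is the product of $g_2$ and the matrix of $z_s$ in the basis $\mathbf e^0_j$. Since $z_s^{\pm1}$ preserves $v$, Lemma \ref{sandwich} shows that $u^rg_3^{\pm1}$ is integral. Hence $v(B(X_{s,j},0))\ge e-2r-1\ge0$. The right side of \eqref{defY} then has valuation at least $p(e-2r)-1\ge N$, so $y_s\in Y$. If $e>n^3$, then $y_s\in Y^+$ by Proposition \ref{main component}. The last assertion holds because $\varphi(g)'=0$ for every change of basis $g$.
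\end{proof}

\section{Comparison with crystalline deformation spaces}\label{sec4}

Put $R=R(\bar\rho)$ and $\fS=W(k)[[u]]$, and let $E\in\fS$ be the Eisenstein polynomial of the chosen uniformizer. We recall some results of Kisin \cite[\S1, Theorem 3.3.8]{K08}. The ring $R[1/p]$ is regular of pure dimension $n^2+efd$. The Breuil--Kisin lattices of height at most $h$ in the \'etale $\varphi$-module of the universal lift are parametrized by a projective $R$-scheme $\cL$, with $\cL[1/p]=\Spec R[1/p]$.

Let $\cX$ be the normalization of the closure of $\cL[1/p]$ in $\cL$. It is normal, flat over $\co$, and proper over the complete local ring $R$. Hence
\begin{equation}\label{pi0}
\pi_0(\Spec R[1/p])=\pi_0(\cX)=\pi_0(\cX\otimes_R\FF).
\end{equation}
Let $\cX_0$ be the reduced scheme underlying $\cX\otimes_R\Fb$. These constructions commute with unramified extensions of $\co$, which we make freely. The complete local rings of $\cX$ at closed points are normal domains of dimension $1+n^2+efd$.

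\subsection{The connection}
Let $\cA$ be a finite product of power series rings over such complete local rings. A \emph{point} of $\cA$ is a continuous $\co$-algebra map to the ring of integers of a finite extension of $\co[1/p]$. An element of $\cA[1/p]$ which vanishes at all points is zero, and one which is integral at all points lies in $\cA$ \cite[7.3.6]{dJ}. Vanishing in $Q\widehat\otimes_{\ZZ_p}\cA$ can also be tested at points when $Q$ is $p$-adically complete and torsion-free, since $Q$ is then topologically free.

Over $\cA$ we have a representation $\rho$, and a free module $\fM$ over $\fS_\cA=(W(k)\otimes\cA)[[u]]$. At each point, $\fM$ specializes to the Breuil--Kisin module of $\rho$. Choose a basis $\mathbf e$, and write $\varphi(\mathbf e)=\mathbf eA$ and $X=E^hA^{-1}$. Testing at points shows that the $i\times i$ minors of $A$ and $X$ are divisible by $E^{d_i}$. In particular we obtain a finite morphism
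\[\theta:\cX_0\to\sK.\]
Let $\Pi$ be the period matrix, which expresses $\mathbf e$ in the standard basis of $\rho$. It satisfies $\varphi\Pi=\Pi A$. Its entries lie in $A_{\inf}\widehat\otimes\cA$, as one checks at points.

Let $S$ be the $p$-adic completion of the divided power envelope of $\fS$ along $E$, and let $c=\varphi(E)/p\in S^\times$. We define $Y$ using a lift $\kappa$ of the image of $c^{-1}$ in $S/(p,\mathrm{Fil}^{p-1}S)=k[u]/u^{e(p-1)}$. Then $Y$ is defined over $\FF$. The equation
\begin{equation}\label{connection}
C=c^{-1}u^{p-1}\varphi(B-hE'),\qquad B=EX^{-1}(X'+CX),
\end{equation}
has a unique solution $C$ in matrices over $(W(k)\otimes\cA[1/p])[[u]]$, by $u$-adic contraction. At a point, $C$ is the matrix in the basis $\varphi(\mathbf e)$ of the connection on
\[S[1/p]\otimes_{\varphi,\fS}\fM=S[1/p]\otimes D_{\rm cris}(\rho)\]
for which $D_{\rm cris}(\rho)$ is horizontal. Indeed, \eqref{connection} says that this connection commutes with Frobenius. We use three known facts at points; see \cite[\S3.2, Proposition 3.5.1, \S5]{L}.
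\begin{itemize}
\item[(a)] $B$ has no pole along $E$ (Griffiths transversality).
\item[(b)] Since $h\le p-2$, the lattice $S\otimes_{\varphi,\fS}\fM$ is stable under the monodromy operator. That is, $uC$ is integral over $S$.
\item[(c)] The identification above is compatible with the crystalline comparison isomorphism. So horizontal sections are $\Gamma_K$-invariant in $\rho\otimes B_{\rm dR}^+$.
\end{itemize}

Part (1) below is a variant of the embedding theorem of \cite[\S2]{BLL}. We give a direct proof, since we also need (2).

\begin{prop}\label{family}
The matrix $C$ has a well-defined image in $M_n(\fS_\cA/E^{p-1})$, with the following properties.
\begin{enumerate}
\item Let $\cD'\subset\cA$ be a closed $\co$-subalgebra containing the coefficients of $A$, of $X$, and of $C$ modulo $E^{2h}$. Then $(X,C)$ defines a point of $Y(\cD'/\varpi)$.
\item Put $C^{[0]}=1$ and $C^{[i+1]}=(C^{[i]})'+CC^{[i]}$. For $\sigma\in\Gamma_K$,
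\[\rho(\sigma)\,\sigma(\varphi\Pi)\equiv\varphi\Pi\cdot\sum_{i<p-1}C^{[i]}\frac{(\sigma u-u)^i}{i!}\pmod{E^{p-1}}.\]
\end{enumerate}
\end{prop}

\begin{proof}
We first note that
\begin{equation}\label{divide}
s\mapsto(s-s(0))/u\quad\text{defines a $W(k)$-linear map}\quad S\to\fS/E^{p-1}.
\end{equation}
Indeed, suppose $s(0)=0$, and write $s=s_1+s_2$ with $s_1\in\fS$ and $s_2\in\mathrm{Fil}^pS$. Then $p^{p-1}$ divides $s_2(0)$, and hence $s_1(0)$. So $s_1\in(u,E^{p-1})$.

By (b), the coefficient of $u^i$ in $uC$ becomes integral after multiplication by $\lfloor i/e\rfloor!$. This holds at every point, and hence over $\cA$. The elements $u^i/\lfloor i/e\rfloor!$ tend to $0$ in $\fS/E^{p-1}$, and $u$ is invertible in $(\fS/E^{p-1})[1/p]$. So $C$ has an image in $M_n(\fS_\cA/E^{p-1})[1/p]$, compatible with specialization. By \eqref{divide} it is integral at all points, and hence integral. At a point, (2) is Taylor's formula combined with (c). So (2) holds over $\cA$.

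We prove (1). By (a), there is a polynomial matrix $\beta$ of degree less than $e$ with
\[A(X'+CX)\equiv E^{h-1}\beta\pmod{E^h}.\]
Division by powers of $E$ preserves $\cD'$. So $\beta$ has coefficients in $\cD'$, and $(X,C)$ defines a point of $Z^f(\cD'/\varpi)$ at which $B\equiv\beta$ modulo $u^e$.

To verify \eqref{defY}, choose a $W(k)$-linear projector $\psi:S\to\mathrm{Fil}^hS$, and let $\varphi_h=p^{-h}\varphi:\mathrm{Fil}^hS\to S$. By $p$-adic contraction, the equation
\[U=c^{-1}u^p\varphi(\beta-hE')+p\,c^{-h}\varphi_h\psi\big(A(uX'+UX)-uE^{h-1}\beta\big)\]
has a unique solution $U\in M_n(S\widehat\otimes\cD')$, and it has a unique solution at each point. At a point, $uC$ is a solution, by (b) and \eqref{connection}: the argument of $\psi$ is then $uE^{h-1}(B-\beta)$, which already lies in $\mathrm{Fil}^h$. So $U$ specializes to $uC$. Applying \eqref{divide} to the equation gives
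\[C\equiv c^{-1}u^{p-1}\varphi(\beta-hE')\quad\text{modulo }p\,M_n(\fS_{\cD'}/E^{p-1}).\]
Finally, $u^{p-1}\varphi(E')$ vanishes modulo $(p,u^N)$. This gives \eqref{defY}.
\end{proof}

\begin{lem}\label{tame}
Suppose $\cA$ is local. Let $\cA\to\FF'[[t]]$ be a local homomorphism, with $\FF'/\FF$ finite, along which $\rho|_{\Gamma_{K_\infty}}$ becomes equal to $\bar\rho|_{\Gamma_{K_\infty}}$. Then $\rho$ becomes equal to $\bar\rho$ if and only if $C$ becomes $0$ modulo $u^N$.
\end{lem}

\begin{proof}
We work in $(A_{\inf}/p)[1/u]\widehat\otimes\FF'[[t]]$. Let $v$ be the infimum of the valuations of the coordinates in a topological $\FF_p$-basis of $\FF'[[t]]$, normalized by $v(u)=1$. The relation $\varphi(\Pi^{-1})=A^{-1}\Pi^{-1}$, read modulo each power of $t$, gives $v(\Pi^{-1})\ge-\eps h$. Hence $v((\varphi\Pi)^{-1})\ge-p\eps h>-N$.

Since $\bar\rho$ is tame, the entries of $\Pi$ lie in $\bar k[[u^{1/q}]]\widehat\otimes\FF'[[t]]$ for some $q$ prime to $p$. An element $\sigma$ of wild inertia fixes $\bar k$, and multiplies $u^{1/q}$ by some $\zeta\in\ZZ_p(1)$. Here $v(\zeta-1)\ge p\eps$. So $\sigma$ fixes $\varphi\Pi$ up to an error of valuation at least $p^2\eps>e(p-1)$. Proposition \ref{family}(2) now reads
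\[(\rho(\sigma)-1)\,\varphi\Pi\equiv\varphi\Pi\cdot\Delta_\sigma\pmod{u^{e(p-1)}},\qquad\Delta_\sigma=\sum_{1\le i<p-1}C^{[i]}\frac{(\sigma u-u)^i}{i!},\]
where we use any integral lift of $C$. We have $v(C^{[i]})\ge v(C)-i+1$. Also $v(\sigma u-u)\ge1+p\eps$, with equality for some $\sigma$ in wild inertia. Hence $v(\Delta_\sigma)=v(C)+v(\sigma u-u)$.

If $\rho=\bar\rho$, then $\rho(\sigma)=1$, and we get $v(C)\ge e(p-1)-N-1-p\eps\ge N$. Conversely, if $v(C)\ge N$, then $v(\rho(\sigma)-1)>0$. As $\rho(\sigma)$ has entries in $\FF'[[t]]$, this forces $\rho(\sigma)=1$. So $\rho$ and $\bar\rho$ agree on wild inertia and on $\Gamma_{K_\infty}$, and hence on $\Gamma_K$.
\end{proof}

\subsection{Lifting curves}

\begin{prop}\label{lifting}
Let $x\in\cX_0(\Fb)$. Choose a basis of $\fM=\theta(x)$, and let $y=(X_j,0)_j\in Y$.
\begin{enumerate}
\item There is a branch of $Y$ at $y$ with the following property. Let $T\to\sK$ be a morphism from a smooth connected curve, sending $t_0$ to $\fM$, and extend the basis near $t_0$. If the germ of $t\mapsto(X_{t,j},0)_j$ at $t_0$ lies on the branch, then some irreducible component of $\cX_0\times_\sK T$ through $(x,t_0)$ maps onto $T$.
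\item If $Y$ has only one branch at $y$, then $\theta^{-1}(\fM)=\{x\}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $x=x_1,\dots,x_s$ be the points of $\theta^{-1}(\fM)$. We enlarge $\FF$ so that these points, the branches and the curve under consideration are defined over $\FF$.

Let $g$ be a change of basis congruent to $1$ modulo $u^N$. It multiplies $X$ on the right by $(X^{-1}\varphi(g)^{-1}X)g$. Since $pN-eh>N$, successive approximation shows that this expression defines a bijection of the group of such $g$ onto itself. So $\cG^f$ classifies mod $p$ Breuil--Kisin modules with bounded matrices, together with a basis modulo $u^N$; this is the argument of \cite[\S2]{PR}.

Let $\cD_0$ be the complete local $\co$-algebra which classifies lifts of $\bar\rho|_{\Gamma_{K_\infty}}$ together with a lattice of height at most $h$ lifting $\fM$. The same argument shows that its tangent space is finite-dimensional, so it is noetherian. Choose a basis $\mathbf e$ of the universal lattice lifting the given one. Put $\cD=\cD_0[[g-1,C]]$, where the variables are the coefficients of two $f$-tuples $g-1$ and $C$ of polynomial matrices of degree less than $N$. Over $\cD$ we use the basis $\mathbf eg$. Let $\cD_Y$ be the largest quotient of $\cD/\varpi$ over which $(X,C)\in Y$. An \'etale $\varphi$-module determines its representation up to a framing, so $\cD_Y$ is a power series ring in $n^2$ variables over $\widehat\co_{Y,y}$. We identify the branches at $y$ with the components of dimension $n^2+D$ of $\Spec\cD_Y$.

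Put $\cA_i=\widehat\co_{\cX,x_i}[[g-1]]$. Send the variable $C$ to the remainder modulo $E^{2h}$ of the matrix of Proposition \ref{family}. This remainder vanishes at the closed point by Lemma \ref{tame}, so we obtain local maps $\cD\to\cA_i$. Let $\cD'$ be the image of $\cD$ in $\prod\cA_i$. By Proposition \ref{family}(1), $\cD'/\varpi$ is a quotient of $\cD_Y$.

\emph{Claim:} $\cA_i$ is finite over $\cD$.

If not, there is a local map $\cA_i\to\FF'[[t]]$ which kills the maximal ideal of $\cD$ but not that of $\cA_i$. Along it $g=1$, the lattice and $\rho|_{\Gamma_{K_\infty}}$ are constant, and $C\equiv0$ modulo $u^N$. By Lemma \ref{tame}, $\rho$ is constant. So the map to $\cL$ is constant while the map to $\cX$ is not. This contradicts the finiteness of $\cX\to\cL$, and proves the Claim.

The ring $\cA_i/\varpi$ is equidimensional of dimension $n^2+efd+fn^2N=n^2+D$. By the Claim, the image of its spectrum in $\Spec\cD_Y$ is a non-empty union of branches.

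For (1), take a branch in the image of $\Spec\cA_1/\varpi$. The germ of $T$, together with the constant representation, gives a map $\cD_Y\to\FF[[t]]$ lying on this branch. By finiteness it extends to a map from $\cA_1$ to a finite extension $\FF'[[t']]$ of $\FF[[t]]$. By Lemma \ref{tame}, $\rho$ is constant along this extension. It therefore defines a formal arc in $\cX_0\times_\sK T$ through $(x,t_0)$ which dominates $T$. Since $\theta$ is finite, (1) follows.

For (2), let $\mathfrak q\subset\cD$ be the prime of the unique branch. It contains the kernel $\mathfrak p_i$ of each map $\cD\to\cA_i$. By Proposition \ref{branches}(1), $(\cD_Y)_{\mathfrak q}$ is a field. So the $\co$-flat ring $\cD'_{\mathfrak q}$ is a discrete valuation ring with uniformizer $\varpi$. Since $\varpi\notin\mathfrak p_i$, the primes $\mathfrak p_i$ are all equal. A $\bar\ZZ_p$-point of $\cD/\mathfrak p_1$ thus lifts to every $\cA_i$. We obtain $s$ crystalline representations with the same restriction to $\Gamma_{K_\infty}$. They are equal, because this restriction is fully faithful on crystalline representations \cite[Corollary 2.1.14]{K06}. So they give a single point of $\cX[1/p]=\Spec R[1/p]$, which specializes to every $x_i$. Hence $s=1$.
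\end{proof}

\section{Main results}\label{sec5}

\subsection{}
We first compare the deformation space with the Kisin variety.

\begin{thm}\label{thmA}
Let $p>2n^4$ and let $\bar\rho$ be semisimple. Suppose that $R(\bar\rho)\ne0$ or that $e>n^3$. Then reduction of Breuil--Kisin modules induces a bijection
\[\pi_0(\Spec R(\bar\rho)[1/p])\xrightarrow{\ \sim\ }\pi_0(C_{e\eta}(\bar\rho)).\]
If $e>n^3$, every component contains a direct sum of representations induced from crystalline characters of unramified extensions of $K$.
\end{thm}

\begin{proof}
If $e=1$, both sides have one element, by \cite[Lemma 2.4.1]{CHT} and Lemma \ref{sandwich}. Let $e\ge2$. By \eqref{pi0}, it suffices to show that $\theta$ is bijective on connected components; the statement over $\FF$ follows by taking Galois orbits.

\emph{Claim 1:} there is at most one point of $\cX_0$ above a graded lattice.

This follows from Propositions \ref{contraction}(3), \ref{branches}(2) and \ref{lifting}(2).

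\emph{Claim 2:} every $x\in\cX_0(\Fb)$ lies in the same connected component as a point above $\gr\theta(x)$.

Consider the contracting curve $\AA^1\to\sK$ of $\theta(x)$. By Propositions \ref{contraction}(2) and \ref{branches}(3), its germ at $s=1$ lies on every branch. By Proposition \ref{lifting}(1), some irreducible component of $\cX_0\times_\sK\AA^1$ contains both $(x,1)$ and a point above $0$. This proves Claim 2.

By Claims 1 and 2, each fibre of $\theta$ lies in a single connected component of $\cX_0$. Since $\theta$ is finite, it remains to show that $\theta$ is surjective. If $e\le n^3$, then $\sK$ has at most one point by Lemma \ref{sandwich}, and $\cX_0$ is non-empty by hypothesis. So assume $e>n^3$.

\emph{Claim 3:} every monomial lattice $\fM\in\sK$ is the reduction of the Breuil--Kisin module of a lift of $\bar\rho$ of the kind described in the theorem.

In a monomial basis, $\varphi$ sends the generator indexed by $w^{-1}a$ to a non-zero scalar multiple of $u^{\nu_a}$ times the generator indexed by $a$. Here $\nu|_{I_j}\in eP$. By Lemma \ref{polytope}(3) we can write $\nu|_{I_j}=\sum_\tau w_\tau\eta$, where $\tau$ runs over the $e$ embeddings of $K$ above $j$. An orbit of $w$ defines a rank one Breuil--Kisin module over an unramified extension $K'$ of $K$. The embeddings of $K'$ are indexed by the pairs $(\tau,a)$ with $\tau$ above $j$ and $a\in I_j$ in the orbit. Choose a crystalline character of $\Gamma_{K'}$ with weight $(w_\tau\eta)_a$ at $(\tau,a)$. The reduction of its Breuil--Kisin module has exponents $\nu_a$, so after an unramified twist it is the given rank one module. The sum over all orbits of the induced representations is crystalline of weight $\eta$, and its Breuil--Kisin module reduces to $\fM$. Its reduction is tame and agrees with $\bar\rho$ on $\Gamma_{K_\infty}$, so it is $\bar\rho$. This proves Claim 3.

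Let $\fM$ be a graded lattice in the image of $\theta$. The unique branch at the corresponding point $y$ is all of $\Spec\widehat\co_{Y^+,y}$. By Proposition \ref{contraction}(1), it contains the germ of every curve in $\sK$ through $\fM$. By Proposition \ref{lifting}(1), the image of $\theta$ contains all these curves, and hence every irreducible subvariety of $\sK$ through $\fM$. By Claim 3 and Lemma \ref{monomial}, the image therefore contains $\sK^{\gr}$. It then contains every contracting curve, so $\theta$ is surjective.

Finally, every connected component of $\sK$ contains a monomial lattice, by Proposition \ref{contraction} and Lemma \ref{monomial}. So the last assertion follows from Claim 3.
\end{proof}

\subsection{}
We now compute the components when $e$ is large. The invariants which separate them generalize the ordinary subrepresentation used by Kisin \cite[\S\S2.4--2.5]{K09}.

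\begin{thm}\label{thmB}
Let $p>2n^4$, let $\bar\rho$ be semisimple, and suppose $e\ge p+n+2$. Then $\pi_0(\sK)$ is in bijection with the set of admissible decompositions of $\bar\rho$.
\end{thm}

\begin{proof}
The hypotheses imply
\begin{equation}\label{large}
e-\eps h=\frac{e(p-n)}{p-1}\ge p+2.
\end{equation}
We describe a monomial lattice by the degrees $x=(x_a)_{a\in I}$ of its generators. Its exponents are $\nu_{wa}=px_a-x_{wa}$, and it lies in $\sK$ if and only if $\nu|_{I_j}\in eP$ for all $j$. In that case $0\le x_a\le\eps h$ by Lemma \ref{sandwich}. Slacks and tight subsets of $I_j$ refer to $\nu|_{I_j}$. By Lemma \ref{polytope}(1) and \eqref{large}, for $a,b\in I_{j-1}$,
\begin{equation}\label{gap}
x_a-x_b>1\quad\text{if some tight subset of $I_j$ contains $wa$ but not $wb$.}
\end{equation}

\emph{Claim 1:} let $x\in\sK$ be monomial, and let $a,b\in I_j$ with $x_a-x_b\ge1$. Suppose that no tight set contains $a$ but not $b$. Then lowering $x_a$ by $1$ and raising $x_b$ by $1$ gives a point in the same connected component of $\sK$.

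Add $tu^{-1}$ times the generator indexed by $a$ to the generator indexed by $b$. As $t\to\infty$, this family tends to the new lattice, so it suffices to show that the family lies in $\sK$. The matrix $A_j$ is multiplied on the left by $1-tu^{-1}E_{ab}$, and $A_{j+1}$ is multiplied on the right by $1+tu^{-p}E_{ab}$. Here $E_{ab}$ is the elementary matrix, and the two operations act on the same matrix if $f=1$. By the Cauchy--Binet formula, the matrices remain bounded if the following hold:
\begin{itemize}
\item every subset of $I_j$ containing $a$ but not $b$ has slack at least $1$;
\item every subset of $I_{j+1}$ containing $wb$ but not $wa$ has slack at least $p+1$.
\end{itemize}
The first condition is our assumption. The second follows from Lemma \ref{polytope}(1) and \eqref{large}, since $\nu_{wa}-\nu_{wb}\ge p-\eps h$. This proves Claim 1.

Call a monomial point of $\sK$ \emph{balanced} if there is a partition $I=I^1\sqcup\dots\sqcup I^s$ into non-empty $w$-stable blocks with two properties. First, each set $(I^t\cup\dots\cup I^s)\cap I_j$ is tight. Second, $|x_a-x_b|\le1$ for $a,b$ in the same $I^t\cap I_j$. By \eqref{gap} there are then no other non-empty tight sets. Let $V_t$ be the summand of $\bar\rho\otimes\Fb$ attached to $I^t$, and let $i=\dim(V_1\oplus\dots\oplus V_t)$. The sum of $\nu$ over $(I^1\cup\dots\cup I^t)\cap I_j$ is $ed_i$ for all $j$, so the sum of $x$ over this set is $\eps d_i$. Hence $(V_1,\dots,V_s)$ is an admissible decomposition, which we call the \emph{type} of $x$.

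\emph{Claim 2:} every connected component contains a balanced point.

Start from a monomial point, and apply Claim 1 with $x_a-x_b>1$ as long as possible. This process stops, since $\sum x_a^2$ decreases and there are finitely many monomial points. Let $T\subset I_j$ be tight for the final point. By \eqref{gap}, for each $a\in w^{-1}T$ and $b\in I_{j-1}\setminus w^{-1}T$ there is a tight set $T_{ab}$ containing $a$ but not $b$. Since the tight sets form a chain, $w^{-1}T=\bigcup_a\bigcap_bT_{ab}$ is tight. Each $I_j$ has at most one tight subset of a given size, so the tight sets cut $I$ into $w$-stable blocks. No further move is possible, so the point is balanced.

\emph{Claim 3:} every admissible decomposition is the type of a balanced point, and two balanced points of the same type lie in the same connected component.

Given a decomposition, distribute the orbits of $w$ into blocks accordingly. Let $i<i'$ be the dimensions of $V_1\oplus\dots\oplus V_{t-1}$ and $V_1\oplus\dots\oplus V_t$. By the determinant condition, we can choose the degrees on each $I^t\cap I_j$ to have sum $\eps(d_{i'}-d_i)$ and to differ from one another by at most $1$. On $I^t\cap I_j$ the exponents then have sum $e(d_{i'}-d_i)$, and differ by at most $p+1\le e$. So they are majorized by $e(i'-1,\dots,i)$. Hence $x\in\sK$, and $x$ is balanced of the given type.

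Let $x$ and $x'$ be balanced of the same type. The connected group $\mathrm{Aut}(\bar\rho\otimes\Fb)$ acts on $\sK$. After permuting isomorphic summands, we may therefore assume that $x$ and $x'$ have the same blocks. They have the same sum on each $I^t\cap I_j$. If $x\ne x'$, there are thus $a,b$ in some $I^t\cap I_j$ with $x_a\ge x'_a+1$ and $x_b\le x'_b-1$. This forces $x_a-x_b=1$. Claim 1 lets us exchange $x_a$ and $x_b$, which gives a balanced point with the same blocks that is closer to $x'$. Claim 3 follows by induction.

\emph{Claim 4:} balanced points in the same connected component have the same type.

Let $\fM\in\sK$ and $1\le i\le n$. The operator $\varphi_i=u^{-ed_i}\bigwedge^i\varphi$ maps $\bigwedge^i\fM_{j-1}$ to $\bigwedge^i\fM_j$. Modulo $u$ it has rank at most $1$, since the elementary divisors of $A_j$ have at most one tight set of size $n-i$. Call $i$ a \emph{break} of $\fM$ if the trace of $\varphi_i^f$ on $\bigwedge^i\fM_0/u$ is non-zero. This trace is a regular function on the projective variety $\sK$, so the set of breaks is locally constant.

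Suppose that $i$ is a break. Choose a decomposable vector $z\in\bigwedge^i\fM_0$ which is not killed by $\varphi_i^f$ modulo $u$. The lines spanned by the $\varphi_i^{fm}(z)$, for $m\ge1$, agree modulo $u$. Since $\varphi$ multiplies the order of a congruence by $p$, they converge $u$-adically. The limit is a decomposable $\varphi_i^f$-stable line which does not depend on $z$. It is therefore the determinant of the $\varphi$-submodule attached to an $i$-dimensional subrepresentation $V(i)$ of $\bar\rho\otimes\Fb$.

The centre of $\mathrm{Aut}(\bar\rho\otimes\Fb)$ acts on this line by a character, which determines the isomorphism class of $V(i)$. Modulo each power of $u$, the line varies algebraically with $\fM$. So lying in a given eigenspace is a closed condition, and the class of $V(i)$ is locally constant. For a balanced point of type $(V_1,\dots,V_s)$, the breaks are the dimensions of the partial sums $V_1\oplus\dots\oplus V_t$, and the $V(i)$ are these partial sums. This proves Claim 4, and the theorem follows from Claims 2, 3 and 4.
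\end{proof}

\subsection{}\label{example}
For smaller $e$, an absolutely irreducible representation can have a disconnected Kisin variety. The following example adapts the second counterexample of \cite[\S4.3]{CN} to the weight $e\eta$.

\begin{prop}\label{counter}
Let $n=3$, $p>162$, $f=2$ and $e=\lfloor(2p-2)/3\rfloor$. There is an absolutely irreducible $\bar\rho$ for which $\sK$ consists of two points.
\end{prop}

\begin{proof}
Put $t=2p-1-3e\in\{1,2,3\}$. Let $M$ have basis $(m_a)_{a\in\ZZ/6}$, with the odd and even indices forming the two sets $I_j$. Define $\varphi(m_a)=u^{\lambda_a}m_{a+1}$, where
\[(\lambda_1,\dots,\lambda_6)=(2e,\ p-t,\ 2e-p+1,\ 0,\ 2e-p+t,\ p-1).\]
This is the $\varphi$-module of a representation $\bar\rho$ induced from a character of the cubic unramified extension of $K$. In the basis $(u^{-1}m_1,m_2,um_3,um_4,m_5,u^{-1}m_6)$ the exponents are
\[(2e-p,\ p-t-1,\ 2e,\ p,\ 2e-p+t+1,\ 0).\]
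In both lists the entries lie in $[0,2e]$, and the odd entries and the even entries each have sum $3e$. So both bases span points of $\sK$.

The degrees $x_a$ of the $m_a$ satisfy $px_a=\lambda_a+x_{a+1}$, and are within $1/10$ of $(\frac43,1,\frac13,0,\frac13,1)$. The relations give $x_2<1<x_6$ and
\[p(x_5+1)=2e+t+x_6>2e+2\eps=2p\eps.\]
Since $um_3$ is a generator of the second lattice, we get $x_3\le2\eps-1<x_5$. So $x_3\not\equiv x_5$ modulo $\ZZ$, and $\bar\rho$ is absolutely irreducible.

By Lemma \ref{sandwich} and the determinant condition, every $\fM\in\sK$ is spanned by $m_1$, $m_2$, $um_3$, $um_4$, $m_5$, $m_6$ and two non-zero vectors
\[\alpha u^{-1}m_1+\beta m_3,\qquad z=\gamma m_4+\delta u^{-1}m_6,\]
with $\alpha,\beta,\gamma,\delta\in\Fb$. Since $\varphi(z)=\gamma m_5+\delta u^{-1}m_1$ lies in $\fM$, we have $\beta\delta=0$. Since $u^{2e}z=\gamma u^{p-1}\varphi(m_3)+\delta u^{p-1-t}\varphi(m_5)$ lies in the span of $\varphi(\fM)$, we have $\alpha\gamma=0$. Only the two lattices above satisfy both conditions.
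\end{proof}

\section{Application to deformation rings}\label{sec6}

We keep the hypothesis $p>2n^4$.

\begin{cor}\label{corA}
Let $\bar\rho$ be semisimple.
\begin{enumerate}
\item If $e(n-1)<p-1$, then $R(\bar\rho)$ is zero or a domain.
\item If $e\ge p+n+2$ and $\FF$ is large enough, then the irreducible components of $\Spec R(\bar\rho)$ are in bijection with the admissible decompositions of $\bar\rho$.
\item If $e\ge p+n+2$ and $\bar\rho$ is absolutely irreducible, then $R(\bar\rho)$ is a domain when $\det\bar\rho=\omega^{-n(n-1)/2}$ on inertia, and is zero otherwise.
\item If $e\ge p+n+2$, $p-1$ divides $e$, and $\bar\rho$ is trivial, then $\Spec R(\bar\rho)$ has $2^{n-1}$ irreducible components.
\item For the representation of Proposition \ref{counter}, $\Spec R(\bar\rho)$ has two irreducible components.
\end{enumerate}
\end{cor}

\begin{proof}
The ring $R(\bar\rho)$ is reduced and $\co$-flat, with regular generic fibre. So its minimal primes correspond to the connected components of the generic fibre. Now combine Theorem \ref{thmA} with Lemma \ref{sandwich}, Theorem \ref{thmB} and Proposition \ref{counter}. In (4) the character $\omega$ is unramified, so the admissible decompositions correspond to the compositions of $n$. All the components are then defined over $\FF$, since they contain monomial lattices.
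\end{proof}

\begin{cor}\label{corB}
Let $\rho:\Gamma_K\to\GL_n(\bar\ZZ_p)$ be potentially crystalline of weight $\eta$. Let $K'/K$ be any finite extension over which $\rho$ is crystalline and has trivial reduction, and whose ramification index over $\QQ_p$ exceeds $n^3$. Then $\rho|_{\Gamma_{K'}}$ lies on the same irreducible component of the crystalline deformation ring as a sum of crystalline characters. In particular, $\rho$ is potentially diagonalizable in the sense of \cite[\S1.4]{BLGGT}.
\end{cor}

\begin{proof}
Apply Theorem \ref{thmA} to the trivial representation of $\Gamma_{K'}$. Its irreducible summands are one-dimensional, so the lifts constructed in Claim 3 of that proof are sums of characters.
\end{proof}

Thus the potential diagonalizability hypothesis in the automorphy lifting theorem \cite[Theorem 4.2.1]{BLGGT} holds for all potentially crystalline representations of weight $\eta$ when $p>2n^4$. For $n=3$ and $p\ge5$, this is due to Bartlett, Le Hung and Levin \cite[Theorem 1.1]{BLL}.

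\end{document}
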